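\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\operatorname{fib}}
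\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pro}{\operatorname{Pro}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\FG}{\mathrm{FG}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\tAlg}{\widetilde{\mathrm{Alg}}}
\newcommand{\hAlg}{\widehat{\mathrm{Alg}}}

\title[Non-commutative Dieudonn\'e theory]{Non-commutative Dieudonn\'e theory via classifying stacks and $\delta$-algebras in prismatic $F$-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite locally free commutative group schemes of $p$-power order are classified by prismatic $F$-gauges. We remove the commutativity hypothesis. We equip the Nygaard filtered prismatic cohomology of a classifying stack $BG$ with the structure of a $\delta$-algebra in pro-$F$-gauges. Over any $p$-complete ring, we show that this invariant is fully faithful on finite locally free group schemes of $p$-power order with nilpotent fibres, and we determine its essential image. There is no restriction on $p$ or on the nilpotency class. Over a $p$-torsion free base, this classifies all finite locally free group schemes of $p$-power order. In general, we show that nilpotence of the fibres cannot be dropped. For commutative $G$, the invariant is the free algebra on the Dieudonn\'e $F$-gauge.
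\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. Dieudonn\'e theory describes commutative finite group schemes of $p$-power order by semilinear algebra. In mixed characteristic, the suitable coefficients come from prismatic cohomology \cite{BS22}. Ansch\"utz and Le Bras \cite{ALB} classified $p$-divisible groups over quasisyntomic rings. Over the same rings, Mondal \cite{Mon} attached an $F$-gauge $\cM(K)$ to a finite locally free commutative group scheme $K$ of $p$-power order, by truncating the cohomology of $B^2K$, and proved that $\cM$ is fully faithful. Building on work of Gardner--Madapusi \cite{GM}, Madapusi and Mondal \cite{MM} extended this to all $p$-adic bases. They identified the image with the $p$-power torsion perfect $F$-gauges of Tor-amplitude $[-1,0]$ and Hodge--Tate weights $\{0,1\}$.

Commutativity is the main hypothesis that remains. In this paper we remove it. The stack $B^2G$ does not exist for non-commutative $G$, but $BG$ does. We keep all of its cohomology, together with the multiplication and the fact that the Frobenius lifts the $p$-th power map. We call this structure a \emph{$\delta$-algebra in $F$-gauges}.

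From now on, a \emph{finite $p$-group} over a ring is a finite locally free group scheme of $p$-power order, not necessarily commutative.

\begin{definition}
Let $G$ be a finite $p$-group over a $p$-adically complete ring $S$. Present $BG$ by a simplicial smooth affine scheme. The partial totalizations of its Nygaard filtered prismatic cohomology form a pro-$F$-gauge with a $\delta$-algebra structure, which the base point augments. We denote it by $\cA(G)$. It does not depend on the presentation (Construction~\ref{cons:stack}).
\end{definition}

Let $\Nil(S)$ be the category of finite $p$-groups over $S$ whose fibres at the points of $\Spec(S/p)$ are nilpotent. Our main result is the following.

\begin{theorem}[Propositions~\ref{prop:ff} and~\ref{prop:image}]\label{thm:main}
Let $S$ be any $p$-adically complete ring. The functor
\[
\cA\colon \Nil(S)^{\mathrm{op}}\longrightarrow\{\text{augmented pro-$\delta$-algebras over }S\}
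\]
is fully faithful. Its essential image consists of the Dieudonn\'e algebras of Definition~\ref{def:dieu}.
\end{theorem}

Roughly speaking, a Dieudonn\'e algebra is one that locally has a finite Sullivan model whose generators are Dieudonn\'e $F$-gauges.

If $S$ is $p$-torsion free, the nilpotence condition is automatic. Indeed, a group of order $p^n$ is \'etale over $S[1/p]$. Its iterated commutator map $G^{n+1}\to G$ is therefore trivial over $S[1/p]$, and hence over $S$ by flatness.

\begin{corollary}
If $S$ is $p$-adically complete and $p$-torsion free, then $\cA$ is an anti-equivalence from the category of all finite locally free group schemes of $p$-power order over $S$ to the category of Dieudonn\'e algebras over $S$.
\end{corollary}

In general, the class of groups in Theorem~\ref{thm:main} is the largest one for which such a statement can hold after every base change.

\begin{theorem}[Proposition~\ref{prop:sharp}]\label{thm:sharp}
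If $G$ is a finite $p$-group over $S$ that does not lie in $\Nil(S)$, then there is an $S/p$-algebra $S'$ such that $\cA$ is not injective on the automorphisms of $G_{S'}$.
\end{theorem}

The next result shows that $\cA$ extends the Dieudonn\'e functor of \cite{Mon,MM}.

\begin{theorem}[Proposition~\ref{prop:free}]\label{thm:free}
Let $K$ be a commutative finite $p$-group and let $n\ge1$. The cohomology of $B^nK$ is the free pro-$\delta$-algebra on $\cM(K)[-n-1]$. In particular, $\cA(K)$ is free on $\cM(K)[-2]$.
\end{theorem}

\begin{remark}
Our model is the description of nilpotent spaces by their cochains, due $p$-adically to Mandell \cite{Man} (see also To\"en \cite{Toe}). The closest version is the one using binomial rings, developed by Ekedahl \cite{Eke}, Horel \cite{Hor}, Kubrak--Shuklin--Zakharov \cite{KSZ} and Antieau \cite{Ant}. From that theory we take the divided power filtration on free algebras, and the plan of treating Eilenberg--MacLane objects first and principal fibrations next. Derived $\delta$-rings were constructed by Holeman \cite{Hol}. Simplicial abelian varieties are used to study $BK$ in \cite{LY}. Kubrak, Li and Mondal have announced a description of the Hodge and de Rham cohomology of $BK$ over a perfect field in terms of the Dieudonn\'e module, which is close in spirit to Theorem~\ref{thm:free}. The commutative classification is an input to our proofs, and we do not reprove it.
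\end{remark}

\begin{remark}
Induction on a central series does not by itself prove Theorem~\ref{thm:main}. A group with nilpotent fibres need not have a central series by flat subgroups, even fppf locally. An example over $\mathbb F_p[\varepsilon]/\varepsilon^2$ is the height one group with restricted Lie algebra $[x,y]=\varepsilon y$, $x^{[p]}=\varepsilon x$, $y^{[p]}=0$. We obtain a central series on an $h$-cover and descend along its derived \v Cech nerve. This needs cohomology that commutes with arbitrary base change, which is why we use pro-objects. We make no claim about the algebra obtained by passing to the limit.
\end{remark}

\subsection{Notations and conventions}\label{sec:conv}
\begin{enumerate}
\item We use $\infty$-categories. Rings other than $S$ may be animated unless they are called discrete, and tensor products are derived. Connectivity is homological, and \emph{bounded below} means $n$-connective for some $n$. We write $\RHom$ for mapping spectra and $\Map$ for mapping spaces. Limits over categories of rings are taken over rings of size less than a fixed large strong limit cardinal.

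\item A finite group scheme over a field is \emph{nilpotent} if it has a central series of closed subgroup schemes. For order at most $p^n$, this is equivalent to the triviality of the iterated commutator $G^{n+1}\to G$. Classifying stacks and cohomology with coefficients in group schemes are formed in the fppf topology.

\item A ring map $P\to P'$ is \emph{descendable} if $P$ lies in the thick tensor ideal of $D(P)$ generated by $P'$. Such maps are stable under composition and base change, and $D(P)$ is the totalization of the derived categories of the \v Cech nerve \cite[\S3.3]{Mat}. They are surjective on spectra. Hence finite locally free modules, finite locally free schemes, and torsors under finite $p$-groups descend along them. An $h$-cover of noetherian rings is descendable \cite[Prop.~11.25]{BS17}. So is the map that adjoins compatible $p$-power roots of a set of elements, since it splits as a map of modules.
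\end{enumerate}

\section{$\delta$-algebras in prismatic $F$-gauges}

In this section we construct the target of $\cA$. We then prove two facts about its mapping spaces, one on pushouts (Lemma~\ref{lem:pushout}) and one on descent (Proposition~\ref{prop:descent}).

\subsection{Preliminaries on prismatic $F$-gauges}

Let $R$ be a $p$-torsion free quasiregular semiperfectoid (qrsp) ring. Choose a map $R_0\to R$ from a perfectoid ring and a generator $\xi$ of the ideal of the prism $\Delta_{R_0}$. Put $d=\varphi^{-1}(\xi)$. \emph{Complete} will mean derived $(p,\xi)$-complete. For an $R$-algebra $P$, we write
\[
\cH(P)=\bigoplus_{i\in\mathbb Z}\mathrm{Fil}^i_{\mathrm{Nyg}}\Delta_P
\]
for the Rees algebra of its prismatic cohomology, and we put $\Lambda=\cH(R)$. The transition maps are multiplication by an element $t\in\Lambda_{-1}$, and there is $u\in\Lambda_1$ with $ut=d$. The maps $\varphi/\xi^i$ form a ring map $\sigma\colon\Lambda\to\Lambda_0$ with $\sigma(u)=1$ and $\sigma(t)=\xi$. For a graded $\Lambda$-module $M$, put $\gr^jM=\cofib(t\colon M_{j+1}\to M_j)$. We call $M$ \emph{effective} if $\gr^jM=0$ for $j<0$.

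Following \cite{Mon}, but without imposing completeness, a \emph{weak $F$-gauge} is an effective graded $\Lambda$-module $M$ with a $\sigma$-semilinear map $\sigma\colon M\to M_0$. These form a stable $\infty$-category $\cW$, with tensor product $\otimes_\Lambda$. Let $E_i$ be the free weak $F$-gauge on an element $e$ of degree $i\ge0$. It has $\Lambda$-basis $e,\sigma e,\sigma^2e,\dots$, and the $E_i$ are compact projective generators of the connective part of $\cW$. An \emph{$F$-gauge} is a complete weak $F$-gauge for which $\sigma^*M\to M_0$ becomes an isomorphism after completion. Thus our $F$-gauges are effective unless otherwise stated. The choice of $\xi$ only serves to trivialize the ideal of the prism.

\begin{definition}
A \emph{test ring} is a $p$-nilpotent animated ring $T$ with $\pi_0(T)/p$ semiperfect, together with a map $R\to T$ from a ring $R$ as above. A $T$-algebra is \emph{admissible} if it is smooth over a test ring over $T$. We write $\FG(T)$ for the category of $\cH(T)$-modules in $F$-gauges, and $\one=\cH(T)$ for its unit.
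\end{definition}

We use the following standard facts; see \cite[\S\S12, 15]{BS22}, \cite[\S5]{BL}, \cite[\S5.5]{Bha} and \cite[\S6]{GM}.
\begin{enumerate}
\item[(H1)] $\cH(P)$ is an $F$-gauge. As a functor to complete $E_\infty$-$\Lambda$-algebras, $\cH$ preserves colimits and satisfies quasisyntomic descent.
\item[(H2)] $\gr^j\cH(P)$ has a natural finite $P$-linear filtration whose graded pieces are the $p$-completions of $\wedge^i\mathbb L_{P/R_0}[-i]$ for $0\le i\le j$.
\item[(H3)] If $P$ is $p$-torsion free and qrsp, then $\cH(P)$ and all $\gr^j\cH(P)$ are discrete and $p$-torsion free. The algebra $\cH(P)$ is connective if $P$ is a test ring, and bounded below if $P$ is admissible.
\item[(H4)] For a test ring $T$, the category $\FG(T)$ is the effective part of $D_{\mathrm{qc}}(T^{\syn})$. For a $T$-algebra $P$, the object $\cH(P)$ is the pushforward of the structure sheaf of $P^{\syn}$.
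\end{enumerate}
The maps $\cH(T)\to\cH(T)/t\to\gr^0\cH(T)=T$ define the \emph{Hodge realization}
\[
N_{\Hdg}=N\otimes_{\cH(T)}T=\bigoplus_{j\ge0}N_{\Hdg,j}.
\]
By (H1) and (H2), we have $\cH(P)_{\Hdg}=\bigoplus_j\wedge^j\mathbb L_{P/T}[-j]$.

\subsection{Free $\delta$-algebras}

\begin{definition}
A \emph{torsion free $\delta$-algebra} is a discrete $p$-torsion free commutative algebra $B$ in weak $F$-gauges such that
\[
\delta(x):=\frac{u^{pi}\sigma(x)-x^p}{p}\quad\text{lies in }B_{pi}\qquad\text{for all }x\in B_i,\ i\ge0.
\]
\end{definition}

If $P$ is $p$-torsion free and qrsp, then $\cH(P)$ is an example. Indeed, $\xi\equiv d^p\pmod p$, so the numerator lies in $\mathrm{Fil}^{pi}\cap p\Delta_P$, which is $p\,\mathrm{Fil}^{pi}$ by (H3).

The condition does not depend on the choices. For another choice $(u',\sigma')$, the element $\epsilon=\sigma(u')$ is a unit. We have $\sigma'=\epsilon^{-i}\sigma$ in degree $i$, and $u'^p\equiv u^p\epsilon\pmod p$ in $\Lambda$.

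For homogeneous elements of non-negative degree, one has
\begin{equation}\label{eq:delta}
\begin{aligned}
\delta(x+y)&=\delta x+\delta y+\tfrac1p\bigl(x^p+y^p-(x+y)^p\bigr)&&(\deg x=\deg y),\\
\delta(xy)&=x^p\delta y+y^p\delta x+p\,\delta x\,\delta y,\\
\delta(tx)&=t^p\delta x+\delta(d)\,u^{p(i-1)}\sigma(x)&&(\deg x=i\ge1),\\
\sigma\delta x&=\delta\sigma x.
\end{aligned}
\end{equation}
The third identity follows from $\xi=u^pt^p+p\delta(d)$.

\begin{lemma}\label{lem:bin}
Let $B$ be a torsion free $\delta$-algebra. Let $M$ be a $B$-module in weak $F$-gauges that has a homogeneous $B$-basis $(e_\alpha)$ in degrees $\ge0$. Then there is a free torsion free $\delta$-algebra $\Bin_B(M)$ over $B$ on $M$, and it is contained in $\Sym_B(M)[1/p]$. For $F_n=\Bin_B(M)\cap\Sym_B^{\le n}(M)[1/p]$, we have $F_n/F_{n-1}=\Gamma^n_B(M)$.
\end{lemma}

\begin{proof}
The operator $\delta$ is defined on $\Sym_B(M)[1/p]$ and satisfies \eqref{eq:delta}. Give $\delta^je_\alpha$ weight $p^j$. Let $F'_n$ be the $B$-span of the monomials of weight at most $n$ in these elements.

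We claim that $\sigma x\in F'_n$ and $\delta x\in F'_{pn}$ for homogeneous $x\in F'_n$ of degree $\ge0$. Elements of $B$ of negative degree lie in $t^kB_0$. So by \eqref{eq:delta}, the claim for $n$ follows from the case $x=\delta^je_\alpha\in F'_{p^j}$ with $p^j\le n$. For these elements, the assertion about $\delta$ is the definition. Moreover $\sigma\delta^je_\alpha=\delta^j(\sigma e_\alpha)$ with $\sigma e_\alpha\in F'_1$, and this lies in $F'_{p^j}$ by induction on $j$. This proves the claim.

It follows that $(\delta^je_\alpha)^p\equiv-p\,\delta^{j+1}e_\alpha$ modulo $F'_{p^j}$. Hence $F'_n/F'_{n-1}$ is spanned by the monomials of weight $n$ with all exponents less than $p$. The leading form of $\delta^je_\alpha$ is $\pm e_\alpha^{p^j}/p^{1+p+\dots+p^{j-1}}$, which is a unit multiple of $\gamma_{p^j}(e_\alpha)$. So the leading forms of these monomials are a basis of $\Gamma^n_B(M)$. Therefore the monomials with exponents less than $p$ are a basis of the $\delta$-algebra $\Bin_B(M):=\bigcup F'_n$, and $F'_n=F_n$.

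Finally, a map from $M$ to a torsion free $\delta$-algebra $B'$ over $B$ extends uniquely to $\Sym_B(M)[1/p]\to B'[1/p]$. The extension commutes with $\delta$, so it carries $\Bin_B(M)$ into $B'$.
\end{proof}

We derive this construction by the method of \cite{BM} and \cite[\S4.2]{Rak}. \emph{Animated $\delta$-algebras} are obtained by freely adjoining sifted colimits to the category of the algebras $\Bin_\Lambda(E)$, where $E$ is a finite sum of the $E_i$. For an animated $\delta$-algebra $B$, let $\cW(B)$ be the category of $B$-modules in $\cW$.

\begin{proposition}\label{prop:monad}
There is a monad $\Bin_B$ on $\cW(B)$ that preserves sifted colimits and commutes with base change in $B$ and $R$. It has a natural exhaustive increasing filtration with graded pieces $L\Gamma^m_B$, $m\ge0$. There is a forgetful functor from its algebras to $E_\infty$-algebras in $\cW(B)$, which preserves limits and colimits. Its algebras are the $\Bin_\Lambda$-algebras under $B$.
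\end{proposition}

\begin{proof}
The category of pairs $(B,M)$ with $M$ connective is freely generated under sifted colimits by the pairs $(\Bin_\Lambda(E),\Bin_\Lambda(E)\otimes E')$, with $E,E'$ finite sums of the $E_i$. Extend the $F_n$ to it by sifted colimits. The graded pieces are the $L\Gamma^m_B$. Hence the extended functors commute with base change, and they agree with those of Lemma~\ref{lem:bin} whenever that lemma applies. In particular, all their composites are discrete on the generating pairs. So the maps $F_aF_b\to F_{ab}$ define a filtered monad, and it receives a map from the filtered free $E_\infty$-algebra monad.

The functor $F_n$ is polynomial of degree $\le n$. By \cite[Thm.~2.19]{BGMN}, for an additive $\infty$-category and a stable target, restriction is an equivalence from polynomial functors on the stable envelope to polynomial functors on the additive category. Apply this to the compact projective objects of $\cW(B)$, and extend by filtered colimits. Composites of polynomial functors are polynomial. Hence the filtered monad, its graded pieces, the base change isomorphisms and the map from the $E_\infty$-monad all extend to $\cW(B)$. Put $\Bin_B=\varinjlim F_n$.

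On free modules, the basis in Lemma~\ref{lem:bin} shows that the direct systems $F_n(M\oplus M')$ and $F_n(M)\otimes F_n(M')$ are ind-isomorphic. This extends in the same way. So the forgetful functor preserves finite coproducts of free algebras. It also preserves limits and sifted colimits, and hence all colimits. For the last assertion, both categories are monadic over $\cW$, and restriction of scalars identifies both monads with $M\mapsto B\otimes\Bin_\Lambda(M)$.
\end{proof}

\begin{construction}\label{cons:alg}
The functors $L\Gamma^m$ commute with base change. So the filtration shows that $\Bin_B$ induces a monad on complete modules. It also shows that this monad preserves $F$-gauges when $B$ is an $F$-gauge.

For a polynomial $R$-algebra $P$, quasisyntomic descent expresses $\cH(P)$ as the limit of $\cH(P')$ over the $p$-torsion free qrsp $P$-algebras $P'$. This makes $\cH(P)$ a complete $\Bin_\Lambda$-algebra. By left Kan extension and (H1), the same holds for every $R$-algebra $P$, functorially in $R\to P$.

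For a test ring $T$, the algebra $\cH(T)$ is connective, so it is an animated $\delta$-algebra. We obtain a monad on $\FG(T)$, which we denote by $\Bin$. Its algebras are the \emph{$\delta$-algebras over $T$}, and they form a category $\Alg(T)$. We have $\cH(P)\in\Alg(T)$ for every $T$-algebra $P$.
\end{construction}

\subsection{Pro-$\delta$-algebras}

\begin{definition}
The monad $\Bin$ acts termwise on $\Pro(\FG(T))$. Let $\tAlg(T)$ be the category of its algebras. Such an algebra is a \emph{pro-$\delta$-algebra} if its underlying pro-object is isomorphic to one with bounded below terms. These form a full subcategory $\hAlg(T)$, which is closed under limits and stable under base change. For a $p$-adically complete ring $S$, put
\[
\hAlg(S)=\lim_T\hAlg(T),
\]
where $T$ runs over the discrete test rings with a map from $S$. An \emph{augmentation} is a map to $\one$.
\end{definition}

There is a limit preserving functor $\Pro(\Alg(T))\to\tAlg(T)$. As for any monad, the bar resolution gives
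\begin{equation}\label{eq:bar}
\Map_{\tAlg(T)}(A,B)\simeq\Tot_{[k]}\Map_{\Pro(\FG(T))}(\Bin^kA,B).
\end{equation}
We control the terms on the right by Tor-amplitude.

\begin{definition}
A $T$-module $Q$ has \emph{level $\ge\ell$} if it is $\omega_1$-compact and $\pi_i(Q\otimes_TD)=0$ for all $i>-\ell$ and all discrete $D$. An $F$-gauge has level $\ge\ell$ if its Hodge realization does.
\end{definition}

This condition is stable under extensions, finite limits, retracts and sequential colimits.

For $N\in\FG(T)$, write
\[
a(N,L)=\RHom_{\cH(T)}(N,L),\qquad b(N,L')=\RHom_{\Delta_T}(N_0,L'),
\]
where $L$ is a complete effective graded module and $L'$ is a complete $\Delta_T$-module. If $L$ is an $F$-gauge, the isomorphism $\sigma^*N\simeq N_0$ gives
\begin{equation}\label{eq:hom}
\RHom(N,L)=\fib\bigl(\mathrm{can}-\sigma\colon a(N,L)\to b(N,L_0)\bigr).
\end{equation}

We also use the following decomposition of $L$. Let $L_\infty=\varprojlim_iL_i$, which we also view as a graded module on which $t$ is invertible. Let $L^{(j)}$ be the module with $L^{(j)}_i=\cofib(L_{\max(i,j)}\to L_i)$. Then $\widehat L:=L/L_\infty$ is the limit of the $L^{(j)}$, and $L^{(0)}=0$. The fibre of $L^{(j+1)}\to L^{(j)}$ is $(\gr^jL)[t]$, generated in degree $j$. It is a module over $\cH(T)^{(1)}=T[t]$.

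\begin{lemma}\label{lem:level}
\leavevmode
\begin{enumerate}
\item Levels add under tensor products. For $\ell\ge0$ and $m\ge1$, the functor $L\Gamma^m$ preserves level $\ge\ell$.
\item Suppose that $N'$ has level $\ge0$ and that the fibre of $N\to N'$ has level $\ge\ell\ge0$. Then the same holds for $\Bin N\to\Bin N'$.
\item There is an absolute constant $c$ such that $a(N,L)$, $b(N,L')$ and $\RHom(N,L)$ are $(\ell-c)$-connective whenever $N$ has level $\ge\ell$ and $L,L'$ are connective.
\item The Hodge realization is conservative on $\FG(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that a $T$-module $Q$ of level $\ge\ell$ is a sequential colimit of perfect complexes of level $\ge\ell$. We may take $\ell=0$. Consider a map $V\to Q$ with $V$ perfect. The module $(\tau_{\le-1}V^\vee)\otimes Q$ has no homotopy in degrees $\ge0$, so the map lifts to $\pi_0((\tau_{\ge0}V^\vee)\otimes Q)$. It therefore lifts to $\pi_0(V'\otimes Q)$ for some connective perfect $V'\to V^\vee$. Thus it factors through $V'^\vee$, which has level $\ge0$. Since $Q$ is a sequential colimit of perfect complexes, the assertion follows.

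(1) By the above, it suffices to treat perfect complexes. For those, $L\Gamma^m(V)$ is dual to $L\Sym^m(V^\vee)$, and $L\Sym^m$ preserves $\ell$-connective modules.

(2) Let $\Phi$ be the fibre. The fibre of $L\Gamma^mN\to L\Gamma^mN'$ has a finite filtration with pieces $L\Gamma^i\Phi\otimes L\Gamma^{m-i}N'$ for $i\ge1$. Now apply (1).

(3) By the first paragraph, $\RHom_T(N_{\Hdg,j},D)$ is $(\ell-1)$-connective for connective $D$. The module $N/t$ is non-negatively graded over $\cH(T)/t$. Filtering it by the degrees of generators gives an exhaustive increasing filtration with pieces $N_{\Hdg,j}\otimes_T\cH(T)/t$. Base change along $\sigma$ gives such a filtration of $N_0/\xi$, with pieces $N_{\Hdg,j}\otimes_T\Delta_T/\xi$. Hence $b(N,L')/\xi$ is $(\ell-2)$-connective. By completeness, so is $b(N,L')$.

Next, $a(N,L_\infty)=b(N,L_\infty)$, and $L_\infty$ is $(-1)$-connective. The spectrum $a(N,(\gr^jL)[t])$ has a finite filtration with pieces $\RHom_T(N_{\Hdg,i},\gr^jL)$ for $0\le i\le j$. This bounds $a(N,\widehat L)$, and hence $a(N,L)$. The last bound follows from \eqref{eq:hom}.

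(4) If $N_{\Hdg}=0$, the same filtrations give $N/t=0$ and $N_0=0$. So $N=0$.
\end{proof}

\begin{definition}
A pro-$F$-gauge has \emph{level $\ge\ell$} if it is isomorphic to one whose terms have level $\ge\ell$. It is \emph{negligible} if it has level $\ge\ell$ for all $\ell$. It is \emph{convergent} if, for every $\ell$, it has a map to a constant object of level $\ge0$ whose fibre has level $\ge\ell$.
\end{definition}

Pro-objects of level $\ge\ell$ are closed under finite limits and cofiltered limits, and so under all limits. In particular, the negligible objects form a stable subcategory closed under limits.

\begin{lemma}\label{lem:negl}
\leavevmode
\begin{enumerate}
\item A negligible object with bounded below terms is zero.
\item $\Bin$ preserves convergent objects.
\item Let $A\to A'$ be a map in $\tAlg(T)$ with negligible fibre, where $A'$ has level $\ge0$. Then $\Map(A',B)\simeq\Map(A,B)$ for all $B\in\hAlg(T)$.
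\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:level}(3), we have $\RHom(\Phi,B)=0$ if $\Phi$ is negligible and $B$ has bounded below terms. This gives (1). Lemma~\ref{lem:level}(2) also holds for pro-objects, because the connecting map $N'\to\Phi[1]$ can be represented termwise after reindexing. This gives (2). It also shows that each $\Bin^kA\to\Bin^kA'$ has negligible fibre, so (3) follows from \eqref{eq:bar}.
\end{proof}

Termwise colimits need not be colimits in a pro-category. The following case is enough for us.

\begin{lemma}\label{lem:pushout}
Let $C=\Bin N$, where $N\in\FG(T)$ has level $\ge2$. Let $A=(A_\alpha)$ be a pro-system of $\delta$-algebras under $C$, each of level $\ge0$. Then $E=(A_\alpha\otimes_C\one)$ has level $\ge0$, and for $B\in\hAlg(T)$ we have
\[
\Map(E,B)\simeq\Map(A,B)\times_{\Map(C,B)}\Map(\one,B).
\]
\end{lemma}

\begin{proof}
Write $C=\one\oplus\overline C$, so that $\overline C$ has level $\ge2$. Let $D_j=A\otimes C^{\otimes j}$ be the bar construction, whose termwise realization is $E$. The skeletal filtration has pieces $A_\alpha\otimes(\overline C[1])^{\otimes j}$, so $E$ has level $\ge0$.

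Tensoring the bar resolution of $A$ with $C^{\otimes j}$ gives a resolution of $D_j$ by the free algebras $\Bin(\Bin^kA\oplus N^{\oplus j})$. It is split on underlying objects, so it is a colimit diagram in $\tAlg(T)$. Hence $D_j$ is the coproduct of $A$ and $j$ copies of $C$. The fibre product in the statement is therefore $\Tot\Map(D_\bullet,B)$. By \eqref{eq:bar}, it remains to show that
\[
\RHom(\Bin^kE,L)\simeq\Tot\RHom(\Bin^kD_\bullet,L)
\]
for every $k$ and every bounded below $L\in\FG(T)$. This holds for each $\alpha$, since $\Bin$ preserves geometric realizations. We must commute the colimit over $\alpha$ with $\Tot$.

The augmentations of the $j$ factors $C$ give commuting idempotents on $D_j$, and hence on $\Bin^kD_j$. For $J\subset\{1,\dots,j\}$, let $V^k_J$ be the summand on which exactly the idempotents indexed by $J$ vanish. We claim that its terms have level $\ge2|J|$.

This is clear for $V^0_J=A\otimes\overline C^{\otimes J}$. The object $V^{k+1}_J$ is filtered with pieces $\bigotimes_IL\Gamma^{m_I}(V^k_I)$, where the sets $I$ with $m_I>0$ have union $J$. So the claim follows by induction from Lemma~\ref{lem:level}(1).

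The normalization of $\Bin^kD_\bullet$ in degree $j$ is $V^k_{\{1,\dots,j\}}$. By Lemma~\ref{lem:level}(3), the $j$-th layer of the $\Tot$ tower is $(j-c')$-connective, with $c'$ independent of $\alpha$ and $j$. So $\Tot$ commutes with the filtered colimit.
\end{proof}

\subsection{Descent for mapping spaces}

\begin{proposition}\label{prop:descent}
Let $A\in\tAlg(T)$ be convergent. Let $P\to P^0$ be a descendable map from an admissible $T$-algebra to a test ring, with \v Cech nerve $P^\bullet$. Then
\[
\Map(A,\cH(P))\simeq\Tot\Map(A,\cH(P^\bullet)).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:bar} and Lemma~\ref{lem:negl}(2), it suffices to prove descent for $\RHom(N,\cH(-))$, where $N$ is a convergent pro-$F$-gauge. Extend $a$ and $b$ to pro-objects by filtered colimits, so that \eqref{eq:hom} remains valid.

We first pass to Nygaard completions. Let $L$ be an $F$-gauge. The element $\xi$ is invertible on $\sigma^*L_\infty$ and $L_0$ is complete, so $\RHom(\sigma^*L_\infty,L_0)=0$. Hence the map $\sigma$ in \eqref{eq:hom} is canonically null on $a(N,L_\infty)$. The map $\mathrm{can}$ identifies $a(N,L_\infty)$ with $b(N,L_\infty)$. Therefore, naturally in $L$,
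\[
\RHom(N,L)\simeq\fib\bigl(a(N,\widehat L)\to b(N,\widehat L_0)\bigr).
\]

Suppose that $L$ is bounded below. Then the $L^{(j)}$ are uniformly bounded below, and
\[
a(N,\widehat L)=\varprojlim_ja(N,L^{(j)}),\qquad b(N,\widehat L_0)=\varprojlim_jb(N,L^{(j)}_0).
\]
Indeed, these formulas hold for constant $N$. For convergent $N$, the error is arbitrarily highly connective by Lemma~\ref{lem:level}(3).

All the $P^n$ are test rings, so this applies to $\cH(P)$ and to each $\cH(P^n)$. It remains to prove that every exact functor on $D(T)$ takes $\gr^j\cH(P)\to\gr^j\cH(P^\bullet)$ to a limit diagram.

Call an augmented cosimplicial $P$-module $Q\to Q^\bullet$ \emph{good} if the tower $\fib(Q\to\Tot_nQ^\bullet)$ is pro-zero. Good objects are closed under extensions and under tensoring with $P$-modules, and exact functors take them to limit diagrams. An object is good if it becomes split after tensoring with $P^0$. This is because the modules whose tensor product with it is good form a thick tensor ideal.

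We now argue as in \cite[Thm.~3.1]{BMS}. By (H2) and the transitivity triangle for $R_0\to P\to P^\bullet$, the diagram $\gr^j\cH(P)\to\gr^j\cH(P^\bullet)$ is a finite extension of shifts of the diagrams
\[
\wedge^r\mathbb L_{P/R_0}\otimes_P\bigl(\wedge^s\mathbb L_{P/P}\to\wedge^s\mathbb L_{P^\bullet/P}\bigr),\qquad r,s\ge0.
\]
The second factor commutes with base change in $P$, and the \v Cech nerve splits after base change to $P^0$. So these diagrams are good.
\end{proof}

\section{Dieudonn\'e theory and classifying stacks}

We first compute the cohomology of abelian schemes and of the stacks $B^nK$. We then treat central extensions, and deduce Theorem~\ref{thm:main} by descent.

\subsection{The pro-$\delta$-algebra associated to a stack}

Let $T$ be a test ring. For $Z=\Spec P$, write $\cH(Z)=\cH(P)$. If $Z$ is smooth over $T$, then $\cH(Z)$ is bounded below and has level $\ge0$.

\begin{lemma}\label{lem:etale}
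Let $Z_\bullet\to Z$ be the \v Cech nerve of an \'etale cover of smooth affine $T$-schemes. Then $\Phi_n=\fib(\cH(Z)\to\Tot_n\cH(Z_\bullet))$ has level $\ge n+1$. Consequently, $\cH$ is an \'etale sheaf on admissible $T$-algebras with values in $\hAlg(T)$.
\end{lemma}

\begin{proof}
The Hodge realization of $\Phi_n$ is
\[
\bigoplus_i\Omega^i_{Z/T}[-i]\otimes_{\mathcal O(Z)}\bigl(\mathcal O(Z_0)/\mathcal O(Z)\bigr)^{\otimes(n+1)}[-n-1],
\]
and $\mathcal O(Z_0)/\mathcal O(Z)$ is flat. So the tower $(\Phi_n)$ is negligible, and it vanishes by Lemma~\ref{lem:negl}(1). For an algebra that is smooth over a test ring $T'$ over $T$, apply this over $T'$ and restrict scalars.
\end{proof}

\begin{construction}\label{cons:stack}
By a \emph{smooth stack} over $T$ we mean an \'etale sheaf of spaces on $T$-algebras that is a colimit of smooth affine $T$-schemes. Restriction to the site of smooth affine $T$-schemes preserves colimits, and it identifies smooth stacks with the sheaves on that site. So Lemma~\ref{lem:etale} gives a functor $X\mapsto\cH(X)\in\hAlg(T)$ that takes colimits to limits. It also gives natural maps
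\[
\eta\colon X(P)\longrightarrow\Map(\cH(X),\cH(P))\qquad(P\text{ admissible}).
\]
The object $\cH(X)$ has level $\ge0$. Exact functors extend to limit preserving functors on pro-categories. So by (H1), the formation of $\cH(X)$ commutes with every base change $T\to T'$ of test rings, and $\cH(X\times X')=\cH(X)\otimes\cH(X')$.

Let $G$ be a finite $p$-group over a discrete ring mapping to $T$. Embed it in $\mathrm{GL}(V)$ by the regular representation. The quotient $\mathrm{GL}(V)/G$ is smooth and affine, and it is a $\mathrm{GL}(V)$-torsor over $BG$. Hence $BG$ is the realization of a simplicial smooth affine scheme $U_\bullet$, and $\cH(BG)$ is the tower $\Tot_n\cH(U_\bullet)$. Its $n$-th layer is a retract of $\cH(U_n)[-n]$, so \emph{$\cH(BG)$ is convergent}.

For a finite $p$-group $G$ over $S$, we let $\cA(G)$ be the family of the $\cH(BG_T)$, augmented by the base point.
\end{construction}

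\subsection{Abelian schemes and commutative group schemes}

We recall the commutative theory, in the contravariant normalization of \cite{Mon}.

\begin{theorem}[{\cite{Mon}, \cite[Thm.~A]{GM}, \cite[Thms.~A, B]{MM}}]\label{thm:input}
Let $S_0$ be a discrete $p$-nilpotent ring. There is an exact anti-equivalence $\cM$ from commutative finite $p$-groups over $S_0$ to $p$-power torsion perfect $F$-gauges of cohomological Tor-amplitude $[-1,0]$ and Hodge--Tate weights $\{0,1\}$. There is also one from $p$-divisible groups to vector bundle $F$-gauges of weights $\{0,1\}$, taking height to rank. Both commute with base change. For an isogeny $H\to H'$ with kernel $K$, we have $\cM(K)=\cofib(\cM(H')\to\cM(H))$. For discrete $S_0$-algebras $P$, there is a natural isomorphism
\begin{equation}\label{eq:flat}
R\Gamma(P,K)\simeq R\Gamma(P^{\syn},\cM(K)^\vee[1]).
\end{equation}
\end{theorem}

For an abelian scheme $A$ over $S_0$, put $\cM(A)=\cM(A[p^\infty])$. By $p$-completion, \eqref{eq:flat} gives the \emph{Kummer map}
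\[
\kappa\colon R\Gamma(P,A)\to\varprojlim_rR\Gamma(P,A[p^r])[1]\simeq R\Gamma(P^{\syn},\cM(A)^\vee[1]).
\]
For an isogeny $A\to A'$ with kernel $K$, the Kummer maps induce \eqref{eq:flat} on fibres.

\begin{remark}
We need these maps for animated $P$ as well. Fppf and \'etale cohomology agree for smooth groups. So $R\Gamma(-,A)$ and $R\Gamma(-,K)[1]$ are the \'etale sheaves of complexes associated with the smooth group stacks $A$ and $BK$. Hence both maps extend, by left Kan extension from smooth $S_0$-algebras and sheafification.

The extension of \eqref{eq:flat} is still an isomorphism. Indeed, both sides preserve Postnikov limits and the pullback squares that define square-zero extensions. For the left side, this holds because each $B^nK$ is a derived algebraic stack. For the right side, the $F$-gauge is a retract of its reduction modulo $p^r$ for large $r$. The connective covers of all shifts of the cohomology of that reduction are derived algebraic stacks, by \cite[Thm.~F]{GM}. Both sides take values in spectra. So the isomorphism passes from discrete rings to split extensions by shifts of discrete modules, then to truncated rings, and then to all rings.
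\end{remark}

In the rest of this subsection and the next, $T$ is a test ring over $S_0$. We use the same letters for objects over $S_0$ and their pullbacks to $T$.

\begin{proposition}\label{prop:abelian}
For an abelian scheme $A$, the class $\kappa(\mathrm{id}_A)\colon\cM(A)[-1]\to\cH(A)$ induces an isomorphism $\Bin(\cM(A)[-1])\simeq\cH(A)$.
\end{proposition}

\begin{proof}
The pro-object $\cH(A)$ is constant, since $A$ has a finite affine cover. Put $M=\cM(A)$ and $g=\dim A$. We have $L\Gamma^m(M[-1])=\wedge^mM[-m]$, so both sides have perfect Hodge realizations. By Lemma~\ref{lem:level}(4), we may assume that $T$ is an algebraically closed field.

Both Hodge realizations then have total dimension $2^{2g}$, and the Hodge cohomology ring of $A$ is generated in degree one. The crystalline cohomology of $A$ is torsion free and its Hodge--de Rham spectral sequence degenerates. So the $H^i(\cH(A))$ are vector bundle $F$-gauges whose Hodge realizations are the Hodge cohomology groups \cite[\S3.5]{Bha}. The class $\kappa(\mathrm{id}_A)$ vanishes on the zero section, so it factors through a map $M\to H^1(\cH(A))$. It suffices to show that this map is an isomorphism.

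Its target has rank $2g$ and weights $\{0,1\}$. So the map is $\cM(f)$ for a homomorphism $f\colon H\to A[p^\infty]$ of $p$-divisible groups of the same height. By naturality of \eqref{eq:flat}, the $A[p]$-torsor $p\colon A\to A$ is induced from an $H[p]$-torsor.

Suppose that $f$ is not an isomorphism. Then the image $K$ of $H[p]$ is a proper subgroup of $A[p]$. The isogeny $A/K\to A$ is then a trivial torsor under the nontrivial finite group $A[p]/K$. This is impossible, because $A/K$ is integral.
\end{proof}

\begin{proposition}\label{prop:free}
Let $K$ be a commutative finite $p$-group, let $n\ge1$, and put $N=\cM(K)[-n-1]$. Then $B^nK$ is a smooth stack, and the map $\Bin N\to\cH(B^nK)$ given by \eqref{eq:flat} has negligible fibre. Hence, for $B\in\hAlg(T)$,
\[
\Map(\cH(B^nK),B)\simeq\Map_{\Pro(\FG(T))}(N,B).
\]
\end{proposition}

\begin{proof}
The first two assertions are Zariski local on $T$. For the second, note that a pro-$F$-gauge is a finite limit of the pushforwards of its restrictions to the intersections of a finite affine cover. These pushforwards preserve levels. So by Raynaud's theorem \cite[Thm.~3.1.1]{BBM}, we may assume that $K$ is the kernel of an isogeny $A\to A'$ of abelian schemes.

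Let $A_\bullet$ be the simplicial abelian scheme that corresponds under Dold--Kan to $A\to A'$, placed in degrees $n$ and $n-1$. Its realization as an \'etale sheaf is $B^nK$, which is therefore a smooth stack. The cosimplicial vector bundle $M^\bullet=\cM(A_\bullet)$ satisfies $\Tot M^\bullet[-1]=N$. By Proposition~\ref{prop:abelian}, our map is the map of towers
\[
\Bin N\longrightarrow\Tot_r\Bin(M^\bullet[-1]).
\]

On $m$-th graded pieces, this is $L\Gamma^mN\to\Tot_r(\wedge^mM^\bullet)[-m]$. The normalization of $\wedge^mM^\bullet$ is a bounded complex of vector bundles. Moreover $\Tot(\wedge^mM^\bullet)[-m]=L\Gamma^mN$, as one sees by dualizing and using that $L\Sym^m$ preserves geometric realizations. So the fibre on each graded piece is a bounded complex of vector bundles in cohomological degrees greater than $r$. Hence the fibre at stage $r$ has level $\ge r+1$. The last assertion follows from Lemma~\ref{lem:negl}(3).
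\end{proof}

\subsection{Central extensions}

The next result is an Eilenberg--Moore theorem.

\begin{proposition}\label{prop:EM}
Let $X$ be a smooth stack over $T$, let $K$ be a commutative finite $p$-group, and let $\widetilde X$ be the fibre of a map $X\to B^2K$. Then $\widetilde X$ is a smooth stack, and $\cH(\widetilde X)$ is the pushout of
\[
\cH(X)\longleftarrow\cH(B^2K)\longrightarrow\one
\]
in $\hAlg(T)$. If $\eta\colon X(T)\to\Map(\cH(X),\one)$ is an equivalence, then the same holds for $\widetilde X$.
\end{proposition}

\begin{proof}
By the presentation in the previous proof, every map to $B^2K$ is null \'etale locally. So $X$ is a colimit of smooth affine schemes $Z$ on which the map is null, and $\widetilde X$ is a colimit of the smooth stacks $Z\times BK$.

Put $N=\cM(K)[-3]$, which has level $\ge2$, and put $C=\Bin N$. Let $Y$ be a presheaf on smooth affine $T$-schemes with a map to $B^2K$, and let $\widetilde Y$ be the fibre. Form the limit of the $\cH(Z)$, over all $Z\to Y$, in the pro-category of $\delta$-algebras under $C$. Its image in $\tAlg(T)$ is $\cH(Y)$, the cohomology of the sheafification of $Y$. Its terms have level $\ge0$, as one sees by writing $Y$ as a filtered colimit of finite colimits of representables.

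Let $E(Y)$ be its termwise tensor product with $\one$ over $C$. There is a natural map $E(Y)\to\cH(\widetilde Y)$. By Lemmas~\ref{lem:negl}(3) and~\ref{lem:pushout} and Proposition~\ref{prop:free}, it suffices to show that its fibre is negligible.

Both sides take colimits of presheaves to limits of pro-$F$-gauges. So we may assume that $Y=Z$ is representable. If $Z\to B^2K$ is null, the map is
\[
\cH(Z)\otimes\Bin(N[1])\to\cH(Z)\otimes\cH(BK),
\]
and Proposition~\ref{prop:free} applies.

In general, choose an \'etale cover of $Z$ on which the map is null, and let $U\subset Z$ be the sieve it generates. The claim holds for $U$, and $\cH(\widetilde Z)=\cH(\widetilde U)$. The fibre of $E(Z)\to E(U)$ is the tower $\Phi_n\otimes_C\one$, with $\Phi_n$ as in Lemma~\ref{lem:etale}. The bar construction filters its $n$-th term with pieces $\Phi_n\otimes(\overline C[1])^{\otimes j}$, which have level $\ge n+1$. So this tower is negligible, and the claim holds for $Z$.

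For the last assertion, $\eta$ is an equivalence for $B^2K$ by Proposition~\ref{prop:free} and \eqref{eq:flat}. Now pass to fibres.
\end{proof}

\subsection{The classification}

\begin{lemma}\label{lem:series}
Let $G$ be a finite $p$-group with nilpotent fibres over a discrete ring $T$. Then $G$ has a model over a finitely generated subring $S_0\subset T$ that acquires a central series by finite locally free subgroups over a finitely generated descendable $S_0$-algebra $S_1$.
\end{lemma}

\begin{proof}
Choose a model over some $S_0$, and choose $n$ such that its order divides $p^n$. The points of $\Spec S_0$ with nilpotent fibre form a closed set, by \S\ref{sec:conv}(2). This set contains the image of $\Spec T$, which is dense. So all fibres of the model are nilpotent.

Consider chains $1=G_0\subset\dots\subset G_n=G$ of finite locally free closed subgroups with $[G,G_i]\subset G_{i-1}$. They are represented by a closed subscheme of a product of Grassmannians of $\mathcal O(G)$. This scheme is proper and surjective over $S_0$. Let $\Spec S_1$ be the disjoint union of the members of a finite affine open cover of it. Then $S_0\to S_1$ is an $h$-cover, so it is descendable.
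\end{proof}

\begin{proposition}\label{prop:ff}
Let $S$ be a $p$-adically complete ring, let $G\in\Nil(S)$, and let $G'$ be any finite $p$-group over $S$. Then the map
\[
\Hom_S(G',G)\longrightarrow\Map_{\hAlg(S)_{/\one}}(\cA(G),\cA(G'))
\]
is an equivalence. The same holds in $\hAlg(T)_{/\one}$ for groups over a discrete test ring $T$.
\end{proposition}

\begin{proof}
We first work over a discrete test ring $T$, and show that
\[
\eta\colon BG(P)\to\Map(\cH(BG),\cH(P))
\]
is an equivalence for every smooth $T$-algebra $P$.

Choose $S_0\to S_1$ as in Lemma~\ref{lem:series}. Over $S_1$, the group $G/G_{i-1}$ is a central extension of $G/G_i$ by $K_i=G_i/G_{i-1}$. So $B(G/G_{i-1})$ is the fibre of a pointed map $B(G/G_i)\to B^2K_i$. By Proposition~\ref{prop:EM} and base change, $\eta$ is an equivalence on every test ring over $T\otimes_{S_0}S_1$.

Let $P^0$ be obtained from $P\otimes_{S_0}S_1$ by adjoining compatible $p$-power roots of a set of $T$-algebra generators of its $\pi_0$. Then $P\to P^0$ is descendable. Every term of its \v Cech nerve is a test ring that receives a map from $T\otimes_{S_0}S_1$. The source of $\eta$ satisfies descent along this nerve by \S\ref{sec:conv}(3). The target does so by Proposition~\ref{prop:descent}, because $\cH(BG)$ is convergent. Hence $\eta$ is an equivalence on $P$.

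Passing to colimits, we get $\Map(X,BG)\simeq\Map(\cH(BG),\cH(X))$ for every smooth stack $X$. Apply this to $X=BG'$ and to $X=\Spec T$, and take fibres. The space of pointed maps $BG'\to BG$ is the set $\Hom_T(G',G)$, so this proves the assertion over $T$.

Finally, each $S/p^r$ has a faithfully flat algebra that is a test ring: tensor with $\mathbb Z_p[p^{1/p^\infty}]^\wedge$ and adjoin $p$-power roots. Discrete test rings over $S$ are closed under underived tensor products. Flat descent and completeness therefore give $\Hom_S(G',G)=\lim_T\Hom_T(G'_T,G_T)$. The assertion over $S$ follows.
\end{proof}

We now describe the essential image. A \emph{Dieudonn\'e $F$-gauge} over a test ring is the pullback, from a discrete $p$-nilpotent ring, of a torsion $F$-gauge as in Theorem~\ref{thm:input}.

\begin{definition}\label{def:dieu}
An augmented pro-$\delta$-algebra $A$ over a test ring $T$ is \emph{cellular} if there is a finite sequence $\one=A_0\to A_1\to\dots\to A_r=A$ of augmented pro-$\delta$-algebras with the following property. Each $A_i$ is the pushout of a diagram $A_{i-1}\leftarrow C_i\to\one$ in $\hAlg(T)_{/\one}$, where $C_i$ is the free pro-$\delta$-algebra on $M_i[-3]$ for a Dieudonn\'e $F$-gauge $M_i$.

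We call $A$ a \emph{Dieudonn\'e algebra} if it is convergent and becomes cellular after base change along a descendable map of test rings. An augmented object of $\hAlg(S)$ is a Dieudonn\'e algebra if all its components are.
\end{definition}

\begin{proposition}\label{prop:image}
The essential image of $\Nil(S)$ under $\cA$ consists of the Dieudonn\'e algebras.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:ff} and flat descent for finite $p$-groups, it suffices to work over a discrete test ring $T$. If $G$ has nilpotent fibres, then $\cH(BG)$ is convergent. By Proposition~\ref{prop:EM}, it becomes cellular over the ring $P^0$ of the previous proof, taken for $P=T$.

Conversely, let $A$ be convergent, and cellular over a descendable $T'$. By Proposition~\ref{prop:free}, augmented maps $\cH(B^2K)\to\cH(Y)$ correspond to pointed maps $Y\to B^2K$, for any pointed smooth stack $Y$. So Proposition~\ref{prop:EM} gives, by induction, $A_{T'}\simeq\cH(BG')$. Here $G'$ is a group in finite locally free derived $T'$-schemes, obtained by iterated central extensions by commutative finite $p$-groups.

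Put $X(P)=\Map(A,\cH(P))$ for admissible $P$. By Proposition~\ref{prop:EM}, the pointed functor $X$ agrees with $BG'$ on test rings over $T'$. By Proposition~\ref{prop:descent}, $X$ is a sheaf on test rings for the topology of descendable maps. Every finitely generated algebra over a test ring has a descendable map to a test ring. Hence $X$ is right Kan extended from test rings, and maps between finite locally free schemes are the same as maps between their functors on test rings.

Thus $\Omega X$ equips $G'$ with a descent datum. We obtain a finite $p$-group $G$ over $T$ that represents $\Omega X$ on test rings. Its fibres are nilpotent, because $\Spec T'\to\Spec T$ is surjective.

Every $G$-torsor is trivialized by a descendable map, so delooping gives a pointed map $BG\to X$ on test rings. This extends to admissible algebras, and so gives an augmented map $f\colon A\to\cH(BG)$. Over $T'$, the map $BG_{T'}\to X_{T'}=BG'$ induced by $f$ on test rings is an isomorphism. Since $X_{T'}$ is also right Kan extended from test rings, $f_{T'}$ is the image of this isomorphism under $\cH$.

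It remains to show that $\Phi=\fib(f)$ vanishes. The $T$-modules $Q$ for which $\Phi_{\Hdg}\otimes Q$ is pro-zero form a thick tensor ideal that contains $T'$. So $\Phi_{\Hdg}=0$.

Fix $\ell$. Choose a map $\cH(BG)\to N'$ with fibre of level $\ge\ell$, where $N'$ is constant and bounded below. Choose a map $A\to N$ with $N$ constant and fibre of level $\ge\ell'\gg\ell$. By Lemma~\ref{lem:level}(3), the composite $A\to N'$ factors through $N$. We obtain a fibre sequence
\[
\Phi\to\fib(N\to N')\to\Psi
\]
with $\Psi$ of level $\ge\ell-1$. The Hodge realization of the middle term is constant and isomorphic to $\Psi_{\Hdg}$. It is therefore a retract of a module of level $\ge\ell-1$. Hence $\Phi$ has level $\ge\ell-1$. Since $\ell$ was arbitrary, $\Phi=0$ by Lemma~\ref{lem:negl}(1).
\end{proof}

\subsection{Group schemes that are not nilpotent}

We end by proving Theorem~\ref{thm:sharp}. After passing to a fibre, we may work over a field. The argument uses the description of Bousfield's homology localization \cite{Bou} by systems of equations, as in \cite{FOS}.

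\begin{proposition}\label{prop:sharp}
Let $G$ be a finite $p$-group over a field $k$ of characteristic $p$ that is not nilpotent. Then there are a discrete $k$-algebra $S'$ and a nontrivial inner automorphism of $G_{S'}$ whose action on the augmented algebra $\cA(G_{S'})$ is homotopic to the identity.
\end{proposition}

\begin{proof}
The lower central series of $G$ stabilizes at a subgroup $\Gamma\ne1$ with $[G,\Gamma]=\Gamma$. So some product of commutators and their inverses defines a schematically dominant map $w\colon(G\times\Gamma)^r\to\Gamma$.

Put $Y_0=\Gamma$. Obtain $Y_{s+1}\to Y_s$ by replacing each factor $\Gamma$ of $Y_s$ by $(G\times\Gamma)^r$, using $w$. These maps are schematically dominant, because $k$ is a field. Put $S'=\varinjlim\mathcal O(Y_s)$. We obtain elements $x_\nu,g_\nu\in G(S')$, indexed by the vertices of a rooted tree, with
\begin{equation}\label{eq:system}
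x_\nu=\prod_{\mu\text{ a child of }\nu}[g_\mu,x_\mu]^{\pm1}.
\end{equation}
Let $x$ be the element at the root. The map $\mathcal O(\Gamma)\to S'$ is injective and $\Gamma$ is not central. So conjugation by $x$ is a nontrivial automorphism of $G_{S'}$.

Let $W$ be the space of all maps $\cA(G_{S'})\to\one$ in $\hAlg(S')$, based at the augmentation. The map $\eta$ gives a homomorphism $\rho\colon G(S')\to\pi_1W$. By \eqref{eq:bar}, $W$ is a limit of infinite loop spaces. Hence $\Map(-,W)$ inverts integral homology equivalences.

Form $W'$ from $W$ by attaching a circle $s_\nu$ for each $\nu$, and a $2$-cell for each relation $s_\nu=\prod[\rho(g_\mu),s_\mu]^{\pm1}$. In the relative cellular chain complex, this cell has boundary $s_\nu$. So $W\to W'$ is a homology equivalence, and any two retractions $W'\to W$ are homotopic relative to $W$. One retraction sends each $s_\nu$ to $1$. By \eqref{eq:system}, another sends $s_\nu$ to $\rho(x_\nu)$. Therefore $\rho(x)=1$.

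As a pointed self-map of $BG$, conjugation by $x$ is the identity map with its pointing changed by the loop $x$. On $\cA(G_{S'})$ it therefore induces the identity map, with its compatibility with the augmentation changed by $\rho(x)$. Since $\rho(x)=1$, this is homotopic to the identity as a map of augmented algebras.
\end{proof}

\end{document}
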